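\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}

\title{Adjoint orbits and the degree of Donaldson hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Donaldson's theorem on symplectic hypersurfaces has no effective form of Fujita or Matsusaka type. For every $N$ we construct closed integral symplectic manifolds of dimension four and six in which none of the classes $[\omega],2[\omega],\dots,N[\omega]$ is dual to a symplectic submanifold. In dimension six one can take $c_1=0$ and keep fixed either the volume and all Chern numbers, or the manifold itself. For hypersurfaces satisfying the Lefschetz hyperplane theorem, as Donaldson's do, we give examples in all higher dimensions, and simply connected ones from dimension ten on.
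\end{abstract}

\section{Introduction}

Our purpose in this paper is to bound from below the degree of symplectic hypersurfaces.
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ which is \emph{integral}, meaning that $[\omega]$ lifts to $H^2(M,\Z)$.
Given a positive integer $k$, a \emph{hypersurface of degree $k$} is a closed symplectic submanifold $D\subset M$, possibly disconnected, which is Poincar\'e dual to $k[\omega]$ over the reals.
We call $D$ \emph{Lefschetz} if the restriction $H^i(M,\R)\to H^i(D,\R)$ is bijective for $i<n-1$ and injective for $i=n-1$.
This holds for instance when the complement of $D$ is Weinstein.
Donaldson proved that Lefschetz hypersurfaces exist in every large degree \cite{Don} (see also \cite{Gir} and \cite[Section 14.5]{MS}).
Thus one has two finite invariants
\begin{equation*}
k_0(M,\omega)\leq k_L(M,\omega),
\end{equation*}
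the least degree of a hypersurface and the least degree of a Lefschetz one.

The threshold in Donaldson's proof depends on the geometry of an auxiliary almost complex structure.
Much more is known when $\omega$ is a K\"ahler form in the class of an ample line bundle $L$.
By Matsusaka's theorem, in the form of \cite{KM}, $k_L$ is bounded in terms of $n$, $L^n$ and $KL^{n-1}$, where $K=-c_1$.
Moreover $K+kL$ is globally generated for $k>n(n+1)/2$ \cite{AS}, and a proof of Fujita's sharp bound $k>n$ has been announced \cite{OAI}.
In particular, $k_L$ is bounded in terms of the dimension for K\"ahler manifolds with $c_1=0$.

This suggests several questions about a general integral symplectic manifold.
Is the least degree bounded in terms of $n$?
Is this true at least when $c_1=0$?
Is it bounded in terms of the characteristic numbers formed from $[\omega]$ and the Chern classes?
Is it bounded as $\omega$ varies on a given manifold?
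Does it help to assume that $M$ is simply connected?

We shall answer these questions in the negative, starting from the description of adjoint orbits given by Della Vedova and Gatti \cite{DVG}.
On a compact quotient of a regular elliptic orbit, the symplectic class is a vector $\varphi$ in a Weyl chamber.
The volume is proportional to the product of the distances of $\varphi$ from the root hyperplanes, while $c_1$ is a signed sum of roots which does not move with $\varphi$.
For $SU(2,1)$ there is a chamber in which this sum vanishes.
When $\varphi$ approaches one of its walls, the volume becomes negligible compared with the Gromov norm of the class dual to $[\omega]^2$, and integrality can be restored on a finite cover.
By a theorem of Taubes, a hypersurface of low degree would then contain a surface whose genus is too small for its homology class.
Developing this mechanism leads to the following

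\begin{thm}\label{thm::main}
For each row of the table below there is a sequence of integral symplectic manifolds $(M_j,\omega_j)$ of dimension $2n$, with the stated properties, along which the stated invariant tends to infinity.
\begin{center}
\begin{tabular}{cccl}
 & $n$ & invariant & properties \\ \hline
(a) & $2$ & $k_0$ & $M_j$ is a product of two surfaces \\
(b) & $3$ & $k_0$ & quotients of adjoint orbits of $SU(2,1)$, $c_1=0$ \\
(c) & $3$ & $k_0$ & trivial complex tangent bundle, fixed volume \\
(d) & $3$ & $k_0$ & fixed manifold and deformation class, $c_1=0$ \\
(e) & $\geq 4$ & $k_L$ & trivial complex tangent bundle, fixed volume \\
(f) & $\geq 5$ & $k_L$ & fixed simply connected manifold
\end{tabular}
\end{center}
\end{thm}

Thus $k_L$ is unbounded in every dimension $2n\geq4$, and for $2n\geq 6$ it is not bounded by any function of the characteristic numbers.
Rows (a)--(d) exclude all hypersurfaces of low degree, hence also symplectic Lefschetz pencils of low degree.
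Rows (e) and (f) concern Lefschetz hypersurfaces only, and we do not know whether that restriction can be removed.

We are not aware of earlier examples in which either invariant is unbounded.
In dimension four, obstructions to representing a homology class by a symplectic surface have been studied by Li \cite{Li} and Hamilton \cite{Ham}.
The manifolds in row (b) are twistor spaces of complex hyperbolic surfaces, whose symplectic geometry goes back to Reznikov \cite{Rez} and Fine and Panov \cite{FP09}. The two-parameter family of forms that we need appears in \cite{AP,DVG}, and its integrality rests on a theorem of Stover and Toledo \cite{ST}.
The torus bundles in rows (c) and (e), together with their Chern classes, are due to Wu \cite{Wu}.
His results are complementary to ours: he used such bundles to show that $c_1[\omega]^{n-1}>0$ does not force the existence of pseudo-holomorphic spheres.
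The passage to simply connected manifolds by resolving an orbifold quotient follows a strategy of Fine and Panov \cite{FP10}.

The paper is organized as follows.

In Section \ref{sec::orbits} we recall the formulas for the volume and the first Chern class of a compact quotient of an orbit.

In Section \ref{sec::bounds} we prove three inequalities satisfied by the degree of a hypersurface (Propositions \ref{prop::four}, \ref{prop::six} and \ref{prop::betti}).

In Section \ref{sec::su21} we apply them to orbits of $SU(2,1)$ (Theorem \ref{thm::su21}).

In Section \ref{sec::jacobi} we pass to orbits of the Jacobi group, for which the volume or the manifold can be kept fixed (Corollaries \ref{cor::volume} and \ref{cor::manifold}).

In Section \ref{sec::simply} we construct the simply connected examples (Theorem \ref{thm::simply}).

In Section \ref{sec::products} we treat dimension four and complete the proof of Theorem \ref{thm::main}.

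Appendix \ref{sec::appendix} describes the Fuchsian group used in Sections \ref{sec::jacobi} and \ref{sec::simply}.

\section{Adjoint orbits and compact quotients}\label{sec::orbits}

This section fixes the notation and collects what we need from \cite{DVG}.
Cohomology has real coefficients unless otherwise stated.
We often denote a closed form and its class by the same letter, and we identify a class of top degree with its integral.

Let $G$ be a connected linear semisimple Lie group with a compact Cartan subgroup $T$, and let $B$ be the Killing form.
Denote by $\mathfrak h_\R^*$ the euclidean space spanned by the roots, and by $h_\psi$ the vector which is $B$-dual to $\psi\in\mathfrak h_\R^*$.
Fix a positive root system $\Delta^+$ with dominant chamber $C$.
Put $\varepsilon_\alpha=-1$ if the root $\alpha$ is compact, and $\varepsilon_\alpha=1$ otherwise.

For each $\psi\in\mathfrak h_\R^*$ the formula
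\begin{equation*}
\omega_\psi(x,y)=\frac1{2\pi}B(ih_\psi,[x,y])
\end{equation*}
defines a closed invariant two-form on $G/T$, which depends linearly on $\psi$.
When $\psi$ is a weight of $T$, this is up to sign the Chern form of the associated homogeneous line bundle.
The tangent space at the identity coset is a sum of real planes indexed by $\Delta^+$.
By \cite[Section 3]{DVG} these planes carry area forms $\eta_\alpha$, independent of $\psi$, such that
\begin{equation*}
\omega_\psi=\sum_{\alpha\in\Delta^+}(\psi,\alpha)\,\eta_\alpha .
\end{equation*}
For $\varphi$ in the interior of $C$, the form $2\pi\omega_\varphi$ is the Kirillov-Kostant-Souriau form of the orbit of $ih_\varphi$.
The canonical almost complex structure $J$ rotates each plane in the sense prescribed by $\eta_\alpha$, and its Chern-Ricci form is computed in \cite[Section 4]{DVG}.
Passing to a quotient as in \cite[Section 7]{DVG}, one has the following

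\begin{prop}\label{prop::orbit}
Let $\Gamma\subset G$ be a torsion-free uniform lattice, and let $M=\Gamma\backslash G/T$ have dimension $2n$.
\begin{enumerate}
\item If $\psi$ is a weight of $T$, then $\omega_\psi$ is integral on $M$.
\item There is $c>0$ such that $\omega_\psi^n=c\prod_{\alpha\in\Delta^+}(\psi,\alpha)$ for all $\psi$.
\item If $\varphi$ is interior to $C$, then $c_1(M,\omega_\varphi)=[\omega_\delta]$, where $\delta=-\sum_{\alpha\in\Delta^+}\varepsilon_\alpha\alpha$.
\end{enumerate}
\end{prop}

We shall also need integral classes which do not come from weights.
Call a class of degree two \emph{decomposable} if it is a sum of products of classes of degree one.

\begin{lem}\label{lem::divisible}
Let $y$ be a rational decomposable class on a closed connected manifold $X$.
For each integer $j\geq1$ the class $y/j$ becomes integral on a finite cover of $X$.
\end{lem}
\begin{proof}
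The cup product is defined over $\Q$, so $dy=\sum_i\alpha_i\beta_i$ for some integer $d\geq1$ and some $\alpha_i,\beta_i\in H^1(X,\Z)$.
On the cover defined by $\pi_1(X)\to H_1(X,\Z/dj)$ each $\alpha_i$ is divisible by $dj$.
\end{proof}

\section{Lower bounds for the degree}\label{sec::bounds}

For a closed oriented surface $C$ with components $C_i$, put $\chi_-(C)=\sum_i\max(0,-\chi(C_i))$.

\begin{defn}
A class $\kappa\in H^2(M)$ is a \emph{Milnor-Wood class} if $|\int_Cf^*\kappa|\leq\chi_-(C)$ for every closed oriented surface $C$ and every continuous map $f:C\to M$.
\end{defn}

Pull-backs of Milnor-Wood classes are Milnor-Wood.
We use two classical sources of such classes.
If $F$ is the positive generator of $H^2(\Sigma,\Z)$ for a surface $\Sigma$ of genus $g\geq2$, then $(2g-2)F$ is Milnor-Wood by Kneser's inequality \cite{Kne}.
On a closed manifold of negative sectional curvature every class of degree two is bounded \cite{Gro}.
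Since the simplicial volume of $C$ is $2\chi_-(C)$, such a class has a positive multiple which is Milnor-Wood.

\begin{prop}\label{prop::four}
Let $(M,\omega)$ be an integral symplectic four-manifold with $\pi_2(M)=0$, and let $\kappa$ be a Milnor-Wood class.
If there is a hypersurface of degree $k$, then
\begin{equation*}
(\kappa-K)\,\omega\leq k\,\omega^2 .
\end{equation*}
\end{prop}
\begin{proof}
Each component of the hypersurface $D$ has positive area, hence is not a sphere.
The adjunction formula then gives $k\kappa\omega\leq\chi_-(D)=-\chi(D)=k^2\omega^2+kK\omega$.
\end{proof}

In dimension six the test surface is provided by the following result of Taubes \cite[Theorem 0.2]{Tau}.

\begin{thm}\label{thm::taubes}
The canonical class of a closed connected symplectic four-manifold with $b^+>1$ is Poincar\'e dual to an embedded, possibly disconnected, symplectic surface.
\end{thm}

\begin{prop}\label{prop::six}
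Let $(M,\omega)$ be an integral symplectic six-manifold with $c_1=0$, and let $\kappa$ be a decomposable Milnor-Wood class.
If there is a hypersurface of degree $k$, then
\begin{equation*}
|\kappa\,\omega^2|\leq4k\,\omega^3 .
\end{equation*}
\end{prop}
\begin{proof}
Let $S$ be a component of the hypersurface $D$.
Its normal bundle has first Chern class $k\omega|_S$, so $K_S=k\omega|_S$ over the reals.
We claim that
\begin{equation}\label{eq::component}
\Big|\int_S\kappa\,\omega\Big|\leq4k\int_S\omega^2 .
\end{equation}

Suppose first that $b^+(S)>1$, and let $C\subset S$ be the surface given by Theorem \ref{thm::taubes}.
By adjunction, $-\chi(C)=2K_S^2=2k^2\int_S\omega^2$.
The area of each component of $C$ is a positive integer, so there are at most $\int_C\omega=k\int_S\omega^2$ components.
Each sphere among them contributes $2$ to $\chi(C)$, whence
\begin{equation*}
k\Big|\int_S\kappa\,\omega\Big|=\Big|\int_C\kappa\Big|\leq\chi_-(C)\leq(2k^2+2k)\int_S\omega^2 .
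\end{equation*}
This gives \eqref{eq::component}.

Suppose now that $b^+(S)=1$.
Then
\begin{equation*}
0<K_S^2=2\chi(S)+3\operatorname{sign}(S)=9-4b_1(S)-b^-(S).
\end{equation*}
Hence either $b_1(S)\leq1$, or $b_1(S)=2$ and the intersection form is positive definite.
In the second case a product $\alpha\beta$ of classes of degree one vanishes because its square does, and in the first case it vanishes trivially.
Since $\kappa$ is decomposable we get $\kappa|_S=0$, and \eqref{eq::component} holds again.

Summing \eqref{eq::component} over the components of $D$ and dividing by $k$ gives the statement.
\end{proof}

In higher dimension we replace gauge theory by the Lefschetz property.
For a manifold of dimension $2n$ put
\begin{equation*}
\beta(M)=b_{n-1}(M)+2\sum_{i=0}^{n-2}(-1)^{n-1-i}b_i(M).
\end{equation*}
If $D$ is a Lefschetz hypersurface, then $b_i(D)=b_i(M)$ for $i\leq n-2$ and $b_{n-1}(D)\geq b_{n-1}(M)$.
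Poincar\'e duality on $D$ thus gives $(-1)^{n-1}\chi(D)\geq\beta(M)$.
On the other hand, $\chi(D)$ can be computed from the total Chern class $c(D)=c(M)(1+k\omega)^{-1}$.
This proves the following

\begin{prop}\label{prop::betti}
If $(M,\omega)$ contains a Lefschetz hypersurface of degree $k$, then
\begin{equation*}
\sum_{i=0}^{n-1}(-1)^ik^{n-i}c_i\,\omega^{n-i}\geq\beta(M).
\end{equation*}
\end{prop}

\section{Orbits of $SU(2,1)$}\label{sec::su21}

Let $G=SU(2,1)$, and choose the positive system in which both simple roots $\gamma_1,\gamma_2$ are non-compact.
This is the second Vogan diagram of type $A_2$ in \cite[Appendix A]{DVG}.
The remaining positive root $\gamma_1+\gamma_2$ is compact, so
\begin{equation*}
\delta=-\gamma_1-\gamma_2+(\gamma_1+\gamma_2)=0 .
\end{equation*}
Let $\varphi_1,\varphi_2$ be the fundamental weights, and let $\omega_t$ be the form associated with $t\varphi_1+(1-t)\varphi_2$.
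It is symplectic for $0<t<1$.
On a compact quotient $M=\Gamma\backslash G/T$ its class is $x+ty$, where $x=[\omega_{\varphi_2}]$ and $y=[\omega_{\varphi_1-\varphi_2}]$ are integral.
By Proposition \ref{prop::orbit} we have $c_1=0$, and $\omega_t^3$ is a positive constant times $t(1-t)$.
Differentiating in $t$ gives
\begin{equation}\label{eq::ratio}
\frac{y\,\omega_t^2}{\omega_t^3}=\frac{1-2t}{3t(1-t)} .
\end{equation}

The manifold $M$ is a sphere bundle over the complex hyperbolic surface $X=\Gamma\backslash G/S(U(2)\times U(1))$.
Up to an overall sign, the holomorphic tangent space of $X$ has weights $\gamma_1$ and $-\gamma_2$.
Since $\gamma_1-\gamma_2=3(\varphi_1-\varphi_2)$, the class $y$ is the pull-back of $\pm K_X/3$.
To make $t$ small we use the following result of Stover and Toledo, who attribute the argument to Bergeron (see \cite[Section 1]{ST}).

\begin{thm}\label{thm::ST}
A compact arithmetic ball quotient of simple type has a finite cover whose canonical class is decomposable.
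\end{thm}

\begin{thm}\label{thm::su21}
There are a constant $c_0>0$ and torsion-free uniform lattices $\Gamma_j\subset SU(2,1)$, for $j\geq3$, such that $\omega_{1/j}$ is integral on $M_j=\Gamma_j\backslash G/T$ and
\begin{equation*}
k_0(M_j,\omega_{1/j})\geq c_0\,(j-2).
\end{equation*}
\end{thm}
\begin{proof}
By Theorem \ref{thm::ST} we can fix a compact complex hyperbolic surface $X$ with $K_X$ decomposable.
After passing to a further finite cover, $X$ is defined by a torsion-free lattice $\Gamma\subset SU(2,1)$.
Since $X$ is negatively curved, there is $c>0$ such that $\kappa=cy$ is a decomposable Milnor-Wood class on $\Gamma\backslash G/T$, hence on all its finite covers.
Lemma \ref{lem::divisible}, applied to $X$, gives a subgroup $\Gamma_j\subset\Gamma$ of finite index for which $y/j$ is integral.
Then $x+y/j$ is integral on $M_j$.
By Proposition \ref{prop::six} and \eqref{eq::ratio} with $t=1/j$, the degree of any hypersurface satisfies
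\begin{equation*}
k\geq\frac{c\,(1-2t)}{12\,t(1-t)}\geq\frac{c}{12}\,(j-2). \qedhere
\end{equation*}
\end{proof}

\section{Orbits of the Jacobi group}\label{sec::jacobi}

The volume of the manifolds just constructed is not under control.
In this section we remedy this by using a non-semisimple group for which the same cancellation of weights takes place.

Let $\HH$ be the upper half-plane, and let $SL(2,\R)$ act by left multiplication on $V=M_2(\R)^s$.
Thus $V$ is the sum of $m=2s$ copies of $\R^2$, and we let $\Omega$ be the sum of their standard area forms.
The group $SL(2,\R)\ltimes V$ acts transitively on $\HH\times V$ with stabilizer $SO(2)$.
Given a positive invariant area form $\sigma$ on $\HH$, it preserves the symplectic forms
\begin{equation*}
\omega_{a,b}=a\Omega+b\sigma,\qquad a,b>0 .
\end{equation*}
These are Kirillov-Kostant-Souriau forms for its Heisenberg extension, the Jacobi group.
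As before, the tangent space is a sum of invariant planes, and $J$ rotates each of them in the positive sense.
The rotation of $\R^2$ by the angle $t$ acts on $\HH$ with derivative $e^{-2it}$ at its fixed point.
Hence the weights of the complex tangent space are
\begin{equation}\label{eq::weights}
\underbrace{1,\dots,1}_{m},\,-2 .
\end{equation}

Compact quotients come from the next lemma, which is proved in Appendix \ref{sec::appendix}.

\begin{lem}\label{lem::group}
There are a subgroup $\Gamma_0\subset SL(2,\R)$ and a $\Gamma_0$-invariant lattice $\Lambda\subset V$ with the following properties.
\begin{enumerate}
\item $\Omega$ is integer valued on $\Lambda$.
\item $\Gamma_0$ acts faithfully and properly discontinuously on $\HH$. The quotient is a sphere with four cone points of order three.
\item $\Gamma_0$ has standard generators $a_1,\dots,a_4$, with $a_i^3=a_1a_2a_3a_4=1$, and $a_1a_2$ is hyperbolic.
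\end{enumerate}
\end{lem}

The orbifold $\Gamma_0\backslash\HH$ has Euler characteristic $-2/3$.
The kernel of the homomorphism to $\Z/3$ given by $a_i\mapsto(-1)^i$ is torsion-free, so it is a surface group of genus two.
Taking cyclic covers, $\Gamma_0$ contains surface groups of every genus $g\geq2$.

Let $\Gamma\subset\Gamma_0$ have finite index, and let $u\in Z^1(\Gamma,V)$ be a cocycle.
The group $\Pi=\Lambda\rtimes\Gamma$ acts on $\HH\times V$ by
\begin{equation*}
(\lambda,\gamma)(z,v)=(\gamma z,\gamma v+\lambda+u(\gamma)).
\end{equation*}
The quotient $M(\Gamma,u)$ is a compact symplectic orbifold which fibres over $\Sigma=\Gamma\backslash\HH$ with general fibre $V/\Lambda$.
It is a manifold if $\Gamma$ is torsion-free, and for $u=0$ this is the construction of \cite{Wu}.
Normalize $\sigma$ so that $\Sigma$ has area one, and put $F=[\sigma]$ and $P=\int_{V/\Lambda}\Omega^m$.
Then
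\begin{equation}\label{eq::numbers}
\omega_{a,b}^{m+1}=(m+1)\,a^mbP,\qquad F\,\omega_{a,b}^m=a^mP .
\end{equation}
By \eqref{eq::weights} the complex tangent bundle is the pull-back of $E^{\oplus m}\oplus E^{-2}$, where $E$ is an orbifold line bundle on $\Sigma$ with $E^{-2}=T\Sigma$.
Therefore
\begin{equation}\label{eq::chern}
c_1=(s-1)\,|\chi(\Sigma)|\,F,\qquad c_i=0\quad\mbox{for } i\geq2 .
\end{equation}
If $s=1$ and $\Gamma$ is torsion-free, the tangent bundle is trivial, since it comes from a bundle of degree zero on a surface.

We next describe the dependence on $u$.
A partition of unity gives a smooth map $f:\HH\to V$, linear in $u$, with $f(\gamma z)=\gamma f(z)+u(\gamma)$.
The map $(z,v)\mapsto(z,v+f(z))$ is $\Pi$-equivariant and identifies $M(\Gamma,0)$ with $M(\Gamma,u)$.
Thus, for given $\Gamma$, all our forms constitute one connected family on one orbifold, whose real cohomology is $H^*(\Pi,\R)$.

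The translation part of the action is the cocycle $\tau+u$ on $\Pi$, where $\tau(\lambda,\gamma)=\lambda$.
The cup product followed by $\Omega$ is a symmetric product on $H^1(\Pi,V)$ with values in $H^2(\Pi,\R)$.
The class of $\Omega$ is represented by the group cocycle whose value at $(g,g')$ is the area of the affine triangle with vertices $0$, $g\cdot0$, $gg'\cdot0$.
This area is $\frac12\Omega\big((\tau+u)(g),\,g(\tau+u)(g')\big)$, so that
\begin{equation}\label{eq::class}
2[\Omega]=\tau^2+2\tau u+q(u)F,
\end{equation}
where the quadratic form $q$ is defined by $u^2=q(u)F$.

The form $q$ is not zero.
Indeed it is non-degenerate on $H^1(\Gamma,V)$ by Poincar\'e duality.
Moreover this space contains $H^1(\Gamma_0,V)$, which is non-zero: a cocycle of $\Gamma_0$ is given by four vectors $u(a_i)$ subject to one equation in $V$, while the coboundaries have dimension at most $\dim V$.

Since $\Omega$ is integer valued on $\Lambda$, products of $\Lambda$-valued cocycles come from $H^2(\Pi,\Z)$.
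This group is finitely generated, and $H^2(\Pi,\Q)$ is the rational cohomology of the space underlying $M(\Gamma,u)$.
Understanding integrality on that space, from \eqref{eq::class} we get the following

\begin{lem}\label{lem::integral}
There is an integer $d\geq1$, independent of $u$ and equal to $1$ if $\Gamma$ is torsion-free, with the following property.
If $j\geq1$ is an integer, $ju$ takes values in $\Lambda$, and $djq(u)+b\in\Z$, then $\omega_{2dj,b}$ is integral on $M(\Gamma,u)$.
\end{lem}

For the rest of this section take $s=1$, and let $\Gamma$ be a surface group of genus $g$.
The class $\kappa=(2g-2)F$ is decomposable and Milnor-Wood, and $c_1=0$.
Hence Proposition \ref{prop::six} and \eqref{eq::numbers} give the following

\begin{thm}\label{thm::jacobi}
If $\omega_{a,b}$ is integral on the six-manifold $M(\Gamma,u)$, then
\begin{equation*}
k_0\geq\frac{g-1}{6b}.
\end{equation*}
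\end{thm}

\begin{cor}\label{cor::volume}
Let $n\geq3$, and equip $M_g=M(\Gamma,0)\times T^{2n-6}$ with the sum of $\omega_{2,1}$ and the standard integral form of the torus.
Then $M_g$ is integral, its complex tangent bundle is trivial, and its volume does not depend on $g$.
As $g\to\infty$ one has $k_L\to\infty$, and also $k_0\to\infty$ if $n=3$.
\end{cor}
\begin{proof}
The first assertions follow from Lemma \ref{lem::integral}, \eqref{eq::numbers} and the remark after \eqref{eq::chern}.
The case $n=3$ is Theorem \ref{thm::jacobi}.

In general $M_g$ is a bundle over $\Sigma$ whose fibre is a torus of dimension $2r$, with $r=n-1$.
In its Leray spectral sequence, $E_2^{p,i}$ is the cohomology of $\Sigma$ with coefficients in a local system of rank $\binom{2r}{i}$.
The terms with $p=0,2$ have dimension bounded independently of $g$.
Those with $p=1$ survive, and their dimension is determined by the Euler characteristic.
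Therefore $b_i(M_g)=(2g-2)\binom{2r}{i-1}+O(1)$.
Using the identity $\sum_{i\geq0}(-1)^i\binom{2r}{l-i}=\binom{2r-1}{l}$ we find
\begin{equation*}
\beta(M_g)=(2g-2)\left[\binom{2r-1}{r-1}-\binom{2r-1}{r-2}\right]+O(1),
\end{equation*}
and the bracket is positive.
Since the Chern classes vanish, Proposition \ref{prop::betti} reads $k_L^n\,\omega^n\geq\beta(M_g)$, whence $k_L\to\infty$.
\end{proof}

\begin{cor}\label{cor::manifold}
Let $g=2$.
The six-manifold $M(\Gamma,0)$ carries deformation equivalent integral symplectic forms with $c_1=0$ and arbitrarily large $k_0$.
\end{cor}
\begin{proof}
The $\Lambda$-valued cocycles form a lattice in $Z^1(\Gamma,V)$, on which $q$ is integer valued and not identically zero.
Hence there is such a cocycle $w$ with $j=|q(w)+1|$ as large as we like.
Take $u=w/j$ and $b=1/j$.
Then $jq(u)+b=(q(w)+1)/j=\pm1$, so $\omega_{2j,b}$ is integral on $M(\Gamma,u)\cong M(\Gamma,0)$.
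Theorem \ref{thm::jacobi} gives $k_0\geq j/6$.
\end{proof}

\section{Simply connected quotients}\label{sec::simply}

Now take $s=2$ and $\Gamma=\Gamma_0$, and write $M_u=M(\Gamma_0,u)$.
This is an orbifold of dimension ten with $c_1=\frac23F$.
Since $1-a_i$ is invertible on $V$, the singular points are isolated.
By \eqref{eq::weights}, and because $-2\equiv1$ modulo $3$, each of them is modelled on the quotient of $\C^5$ by the scalar action of $\Z/3$.

We shall blow up these points.
Integrality forces the exceptional divisors to have a definite size, whereas the base $\Sigma$ must have small area.
We therefore wind a large disc many times around the base, and separate its sheets by means of the cocycle $u$.
The idea is that of Polterovich's embedding of large balls into the product of a small torus and a plane (see \cite{Guth}).

Write $\bar\gamma(v)=\gamma v+u(\gamma)$ for the affine action of $\gamma\in\Gamma_0$, and put $h=a_1a_2=(a_3a_4)^{-1}$.
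Let $p_i\in V$ be the fixed point of $\bar a_i$, which depends linearly on $u$.
The fixed set of $\bar a_i$ in $V/\Lambda$ is
\begin{equation*}
\Phi_i=\big(p_i+(1-a_i)^{-1}\Lambda\big)/\Lambda ,
\end{equation*}
and $(1-a_i)^{-1}\Lambda\subset\frac13\Lambda$ because $(1-a_i)(1-a_i^2)=3$.
The singular points of $M_u$ correspond to the points of $\Phi_1\sqcup\dots\sqcup\Phi_4$.

\begin{lem}\label{lem::generic}
For almost every $u\in Z^1(\Gamma_0,V)$, the map $(l,p)\mapsto\bar h^lp\in V/\Lambda$ is injective on $\Z\times(\Phi_1\sqcup\Phi_2)$, and also on $\Z\times(\Phi_3\sqcup\Phi_4)$.
\end{lem}
\begin{proof}
The two assertions are proved in the same way, so consider the first.
It can fail only if $\bar h^lp_i-p_{i'}\in\frac13\Lambda$ for some $l\in\Z$ and $i,i'\in\{1,2\}$ with $i\leq i'$ and $(l,i')\neq(0,i)$.
It is enough to show that each of these countably many linear functions of $u$ is non-zero.

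A cocycle amounts to a quadruple $(p_1,\dots,p_4)$ such that $\bar a_1\bar a_2$ and $\bar a_3\bar a_4$ have the same fixed point $p_0$.
This condition can always be met by translating the pair $(p_3,p_4)$.
Hence $w=p_1-p_2$ takes all values in $V$.
From $\bar hp_2=\bar a_1p_2=p_2+(1-a_1)w$ we get
\begin{equation*}
(h-1)(p_2-p_0)=(1-a_1)w,\qquad(h-1)(p_1-p_0)=(h-a_1)w .
\end{equation*}
The operators $1-a_1$, $h-a_1=a_1(a_2-1)$, and $h^l-1$ for $l\neq0$, are invertible.
This settles the case $i=i'$.
In the remaining case
\begin{equation*}
(h-1)(\bar h^lp_1-p_2)=\big(h^{l+1}-1-(h^l-1)a_1\big)w .
\end{equation*}
For $l=0$ the operator on the right is $h-1\neq0$.
If it vanished for some $l\neq0$, the elliptic element $a_1$ would commute with the hyperbolic element $h$, which is impossible.
\end{proof}

\begin{prop}\label{prop::balls}
Let $u_0$ be as in Lemma \ref{lem::generic}, and let $b_0>0$.
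There are a neighbourhood $\mathcal U$ of $u_0$ and a number $a_0$ such that, for $u\in\mathcal U$, $a\geq a_0$ and $b\geq b_0$, the singular points of $(M_u,\omega_{a,b})$ have pairwise disjoint neighbourhoods symplectomorphic to
\begin{equation*}
\{z\in\C^5 \mid \pi|z|^2<4\}/(\Z/3).
\end{equation*}
\end{prop}
\begin{proof}
A simple closed curve representing $h$ divides $\Sigma$ into two discs, each containing two cone points.
We work over the interior of the disc containing the cone points $x_1,x_2$ of $a_1,a_2$. The other disc is treated in the same way.

Choose a closed annulus $A$ parallel to the boundary and surrounding $x_1$ and $x_2$.
Join $x_1,x_2$ to a base point on the inner boundary of $A$ by the arcs which define the generators $a_1,a_2$.
Separate the two arcs slightly at the base point, and thicken them to disjoint discs $R_1,R_2$, so that $x_i$ is interior to $R_i$ and $R_i$ meets $A$ in a boundary arc.
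Along this arc attach to $R_i$ a long compact rectangle taken from the universal cover $\tilde A$ of $A$.
The result is a disc $Q_i$ with one cone point, immersed in $\Sigma$.
We take the rectangle so long that the triple orbifold cover $\hat Q_i$ has area greater than $4$ with respect to $b_0\sigma$.

The pull-back of $M_u$ to $Q_i$ is $(\hat Q_i\times V/\Lambda)/\langle\bar a_i\rangle$, with the product symplectic form.
Let $B_i\subset V$ be a small ball about the origin for the $a_i$-invariant metric defined by $\Omega$ and $J$.
For $i=1,2$ and $p\in\Phi_i$ we get symplectic immersions
\begin{equation}\label{eq::immersions}
\big(\hat Q_i\times(p+B_i)\big)/\langle\bar a_i\rangle\longrightarrow M_u .
\end{equation}
Over $R_i$ these are injective with disjoint images as soon as $B_i$ is small.
Over $A$ they are the natural maps from the product of the rectangle and $p+B_i$ to $(\tilde A\times V/\Lambda)/\langle\bar h\rangle$.
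By compactness of the rectangles, only finitely many powers of $\bar h$ can produce an overlap.
By Lemma \ref{lem::generic} and continuity, none does if the $B_i$ are small and $u$ lies in a small neighbourhood $\mathcal U$ of $u_0$.
Thus the maps \eqref{eq::immersions} are disjoint embeddings, and the choices made do not depend on $a$ or $b$.

For $b\geq b_0$, the equivariant Moser theorem shows that $(\hat Q_i,b\sigma)$ contains a round disc of area $4$ on which $\Z/3$ acts by rotations.
For large $a$, the ball $(B_i,a\Omega)$ has capacity greater than $4$.
The product of the two contains the required invariant ball.
\end{proof}

\begin{lem}\label{lem::kronecker}
For almost every $u_0\in Z^1(\Gamma_0,V)$ and every open interval $I\subset(0,\infty)$, there are $u$ arbitrarily close to $u_0$, $a$ arbitrarily large, and $b\in I$, such that $\omega_{a,b}$ is integral on $M_u$.
\end{lem}
\begin{proof}
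Take coordinates on $Z^1(\Gamma_0,V)$ with respect to a basis of the lattice of $\Lambda$-valued cocycles.
Since $q$ is a non-zero quadratic form, for almost every $u_0$ the number $1$, the coordinates of $u_0$ and the number $q(u_0)$ are linearly independent over $\Q$.
Fix $b_*\in I$, and let $d$ be as in Lemma \ref{lem::integral}.
By Kronecker's theorem there is a sequence of integers $j\to\infty$ along which $ju_0$ tends to zero modulo the lattice, and $djq(u_0)$ tends to $-b_*$ modulo $\Z$.
Define $u_j$ by requiring that $ju_j$ be the lattice point nearest to $ju_0$.
Then $j(u_j-u_0)\to0$, hence $j(q(u_j)-q(u_0))\to0$.
Thus there are numbers $b_j\to b_*$ with $djq(u_j)+b_j\in\Z$, and Lemma \ref{lem::integral} applies.
\end{proof}

Suppose that $(u,a,b)$ satisfies the conclusion of Proposition \ref{prop::balls}.
At each singular point remove the region $\pi|z|^2<3$ and collapse the circles on its boundary.
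This symplectic cut \cite{Ler} is a smooth symplectic manifold $(Y,\tilde\omega)$, since the circle $S^1/(\Z/3)$ acts freely on $S^9/(\Z/3)$.
Each singular point is replaced by a divisor $Z_\nu\cong\C P^4$ with normal bundle $\mathcal O(-3)$, whose lines have area $3$.
If $\pi:Y\to M_u$ contracts these divisors, we thus have
\begin{equation}\label{eq::blowup}
[\tilde\omega]=\pi^*[\omega_{a,b}]-\sum_\nu[Z_\nu].
\end{equation}
In particular $\tilde\omega$ is integral whenever $\omega_{a,b}$ is.
Shrinking the balls does not change the smooth manifold $Y$, and the orbifolds $(M_u,\omega_{a,b})$ form a connected family.
Hence $Y$ does not depend on $(u,a,b)$.

\begin{lem}\label{lem::Y}
The manifold $Y$ is simply connected, and
\begin{equation*}
\tilde\omega^5=5a^4bP+C_0,\qquad c_1\tilde\omega^4=\tfrac23a^4P+C_1,\qquad c_i\,\tilde\omega^{5-i}=C_i\quad(2\leq i\leq5),
\end{equation*}
where the constants $C_i$ do not depend on $(u,a,b)$.
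\end{lem}
\begin{proof}
By Armstrong's theorem \cite{Arm}, the fundamental group of the space $M_u$ is the quotient of $\Pi$ by the subgroup generated by the elements having a fixed point in $\HH\times V$.
All elements $(\lambda,a_i)$ have one, and they generate $\Pi$.
Hence $M_u$ is simply connected.
In passing to $Y$ we replace cones by simply connected disc bundles with the same boundaries, so $Y$ is simply connected by van Kampen's theorem.

For $1\leq i\leq4$, the class $c_i(Y)-\pi^*c_i(M_u)$ vanishes outside these disc bundles.
It is therefore a linear combination of the classes $[Z_\nu]^i$, with coefficients determined by the local model.
The product of $[Z_\nu]$ with any class of positive degree pulled back from $M_u$ is zero.
The formulas now follow from \eqref{eq::numbers}, \eqref{eq::chern} and \eqref{eq::blowup}, together with $c_5=\chi(Y)$.
\end{proof}

\begin{thm}\label{thm::simply}
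For each $n\geq5$ and each $N$, the simply connected manifold $Y\times\C P^{n-5}$ carries an integral symplectic form with $k_L>N$.
\end{thm}
\begin{proof}
Let $I=(\frac1{4nN},\frac1{2nN})$, and choose $u_0$ satisfying both Lemma \ref{lem::generic} and Lemma \ref{lem::kronecker}.
By Proposition \ref{prop::balls} we obtain integral forms $\tilde\omega$ on $Y$ with $b\in I$ and $a$ arbitrarily large.
Put $r=n-5$, and let $\omega=\tilde\omega+e\,\omega_{FS}$, where $e$ is a positive integer and the Fubini-Study form gives area one to lines.

The left hand side of the inequality in Proposition \ref{prop::betti} is a polynomial in $e$ of degree at most $r$.
By Lemma \ref{lem::Y}, for $1\leq k\leq N$ the coefficient of $e^r$ is
\begin{multline*}
\binom n5k^n\cdot5a^4bP-\binom{n-1}4k^{n-1}\cdot\tfrac23a^4P+O(1)\\
=\binom{n-1}4k^{n-1}a^4P\big(nkb-\tfrac23\big)+O(1),
\end{multline*}
where the error is bounded independently of $a$.
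Since $nkb<\frac12$, this is at most $-\frac16a^4P+O(1)$.
Taking $a$ large, and then $e$ large if $r>0$, we make the left hand side smaller than the fixed number $\beta(Y\times\C P^r)$ for all $k\leq N$.
Hence there is no Lefschetz hypersurface of degree at most $N$.
\end{proof}

\section{Products of surfaces}\label{sec::products}

In Sections \ref{sec::su21} and \ref{sec::jacobi}, weights of opposite sign cancel in the canonical class but not in a Milnor-Wood class.
In dimension four a similar cancellation is produced by a surface which has degrees of opposite sign over the two factors of a product.

Let $\Sigma$ have genus two, let $\sigma$ be an area form of total area one, and let $\iota$ be a reflection of $\Sigma$ with $\iota^*\sigma=-\sigma$.
Denote by $\sigma_1,\sigma_2$ the two pull-backs of $\sigma$ to $X=\Sigma\times\Sigma$.
The graph $L$ of $\iota$, oriented by the first projection, satisfies $\int_L\sigma_1=1$ and $\int_L\sigma_2=-1$.
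It is symplectic for the form $2\sigma_1+\sigma_2$, which restricts to $\sigma$ on it.
Since $K=2\sigma_1+2\sigma_2$, we have $KL=0$, and $L^2=2$ by adjunction.

We now inflate along $L$, following Lalonde and McDuff (see \cite{McD}).
A neighbourhood of $L$ is a disc bundle with the form $(1-2\rho)\sigma+d\rho\wedge\alpha$.
Here $\rho\geq0$ is the area coordinate of the fibre, and $\alpha$ is a connection form of period one with $d\alpha=-2\sigma$.
Let $f(\rho)$ be a non-increasing function which equals $1$ near $0$ and vanishes near the boundary.
Then $-d(f\alpha)=2f\sigma-f'd\rho\wedge\alpha$ is a Thom form of $L$, and adding any non-negative multiple of it keeps the form symplectic.
Hence $X$ has a symplectic form $\omega$, with unchanged canonical class, such that
\begin{equation*}
[\omega]=2\sigma_1+\sigma_2+3[L].
\end{equation*}
For the Milnor-Wood class $\kappa=2\sigma_1$ one computes
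\begin{equation}\label{eq::product}
\omega^2=4+6+18=28,\qquad(\kappa-K)\,\omega=-2\sigma_2\,\omega=2 .
\end{equation}

\begin{thm}\label{thm::four}
Let $X_j$ be the cover of $X$ defined by $\pi_1(X)\to H_1(X,\Z/j)$.
Then $X_j$ is a product of two surfaces, $\omega/j$ is integral on it, and $k_0(X_j,\omega/j)\geq j/14$.
\end{thm}
\begin{proof}
The cover is the product of the corresponding covers of the two factors.
Every integral class of degree two on $X$ is a sum of products of integral classes of degree one, so $\omega/j$ is integral on $X_j$ by the proof of Lemma \ref{lem::divisible}.
Both sides of the inequality in Proposition \ref{prop::four} are multiplied by the degree of the cover.
By \eqref{eq::product} it becomes $2/j\leq28k/j^2$.
\end{proof}

We can now give the following

\begin{proof}[Proof of Theorem \ref{thm::main}]
Row (a) is Theorem \ref{thm::four}, and row (b) is Theorem \ref{thm::su21}.
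Rows (c) and (e) are Corollary \ref{cor::volume}, row (d) is Corollary \ref{cor::manifold}, and row (f) is Theorem \ref{thm::simply}.
\end{proof}

Our bounds on $k_0$ use the fundamental group, and they require the hypersurface to have dimension at most four.
We therefore leave open the following

\begin{que}
Is $k_0$ unbounded in each dimension $2n\geq8$?
Is it unbounded among simply connected manifolds of dimension four or six?
\end{que}

\appendix
\section{The group $\Gamma_0$}\label{sec::appendix}

We prove Lemma \ref{lem::group} by means of the classical maximal order in the quaternion algebra of discriminant six.
Consider the matrices
\begin{equation*}
\qi=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\qj=\begin{pmatrix}\sqrt3&0\\0&-\sqrt3\end{pmatrix},\qquad
\qk=\qi\qj=-\qj\qi .
\end{equation*}
Let $\mathcal O\subset M_2(\R)$ be the lattice of all $x=\frac12(x_0+x_1\qi+x_2\qj+x_3\qk)$, where the $x_\nu$ are integers of the same parity.
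It is generated by the ring $\Z[\qi,\qj]$ and by $\xi=\frac12(1+\qi+\qj+\qk)$.
The products of $\xi$ with $\qi$ and $\qj$, on either side, lie in $\mathcal O$, and $\xi^2=\xi+1$.
Hence $\mathcal O$ is a ring.
The sum of the area forms of the two columns is
\begin{equation*}
\Omega(x,y)=\tfrac12(x_0y_1-x_1y_0)+\tfrac32(x_2y_3-x_3y_2),
\end{equation*}
which is an integer for $x,y\in\mathcal O$.
We take $\Lambda=\mathcal O^s$.

The following elements have determinant one.
\begin{center}
\begin{tabular}{ccc}
element & trace & relation \\ \hline
$a=\frac12(-1-3\qi+\qj+\qk)$ & $-1$ & $a^3=1$ \\
$r=(1+\qi)/\sqrt2$ & $\sqrt2$ & $r^4=-1$ \\
$ar$ & $\sqrt2$ & $(ar)^4=-1$
\end{tabular}
\end{center}
They are elliptic, and $a$ does not commute with $r$.
Hence they are rotations about the vertices of a hyperbolic triangle through twice its angles.
The traces show that the angle at the first vertex is $\pi/3$ or $2\pi/3$, and that the other two are $\pi/4$ or $3\pi/4$.
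Since the sum is less than $\pi$, the angles are $\pi/3,\pi/4,\pi/4$.
Thus $a$ and $r$ generate the $(3,4,4)$ triangle group in $PSL(2,\R)$.

The homomorphism from this group to $\Z/4$ given by $a\mapsto0$, $r\mapsto1$ defines the cyclic cover of the sphere branched at the two points of order four.
Its kernel is therefore the group of a sphere with four cone points of order three.
Standard generators are $a_i=r^{i-1}ar^{1-i}$, namely
\begin{align*}
a_1&=\tfrac12(-1-3\qi+\qj+\qk), & a_2&=\tfrac12(-1-3\qi-\qj+\qk),\\
a_3&=\tfrac12(-1-3\qi-\qj-\qk), & a_4&=\tfrac12(-1-3\qi+\qj-\qk).
\end{align*}
The defining relations $a_i^3=1$ and $a_1a_2a_3a_4=(ar)^4r^{-4}=1$ hold already in $SL(2,\R)$.
Hence the group $\Gamma_0\subset SL(2,\R)$ generated by the $a_i$ maps isomorphically onto this kernel.
It is contained in $\mathcal O$, so it preserves $\Lambda$.
Finally, $a_1a_2$ has trace $-4$, and is therefore hyperbolic. \qed

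\end{document}
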